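\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathfrak V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\slt}{\mathfrak{sl}_2}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Group laws and derived length]{Every Group Law Bounds the Derived Length\\ Away from Finitely Many Primes}
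\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the problem and main results}

An Engel identity constrains a finite group in two ways. By Zorn's theorem it forces nilpotency. By Zelmanov's work it also bounds the nilpotency class, provided that finitely many primes, depending on the identity, do not divide the order of the group (see \cite{Ze2}, \cite{BM1}).

Bandman, Greuel, Grunewald, Kunyavski\u\i, Pfister and Plotkin \cite{B6} found the counterpart of the first statement for solvability. They put
\begin{equation}\label{eq:u}
u_1=x^{-2}y^{-1}x,\qquad u_{n+1}=[xu_nx^{-1},\,yu_ny^{-1}]
\end{equation}
and proved that the finite solvable groups are exactly the finite groups satisfying one of the laws $u_n\equiv1$. Another such sequence is given in \cite{BWW}. A group satisfying one of the laws $u_n\equiv1$ is called \emph{quasi-Engel}. The counterpart of the second statement remained open in \cite{B6}. Conjecture 1.9 of that paper predicts that residually finite quasi-Engel groups are locally solvable, and Problem 1.12 asks, in effect, for a bound on the derived length.

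We prove such a bound away from finitely many primes. It holds for every law, and it does not depend on the number of generators.

\begin{theorem}\label{th:main}
For every non-trivial word $w$ there are integers $d=d(w)$ and $p_0=p_0(w)$ with the following property. If a finite group satisfies the law $w\equiv1$ and its order has no prime divisor smaller than $p_0$, then it is solvable of derived length at most $d$.
\end{theorem}

The bound passes to inverse limits and to residual closures. This gives the following.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item For $p\ge p_0(w)$, every pro-$p$ group satisfying $w\equiv1$ is solvable of derived length at most $d(w)$.
\item A group which is residually a finite $p$-group for infinitely many primes $p$ is either solvable or satisfies no law at all.
\item Let $G$ satisfy $u_n\equiv1$ and be approximated by finite groups whose orders have no prime divisor smaller than $p_0(u_n)$. Then $G$ is solvable of derived length at most $d(u_n)$.
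\end{enumerate}
\end{corollary}

Some primes have to be excluded, even for quasi-Engel groups. In the Appendix we give, for each prime $p$, a finitely generated non-solvable quasi-Engel group which is residually a finite $p$-group. So the conjecture of \cite{B6} fails as stated, but for each fixed $n$ it holds in a stronger form outside a finite set of primes.

\subsection{Earlier work and further problems}

Burns and Medvedev \cite{BM2} described the laws that force virtual nilpotency in residually finite groups. For arbitrary laws, de Cornulier and Mann \cite{CM} constructed finitely generated residually finite groups which satisfy a law and are not virtually solvable. The example in our Appendix is modelled on theirs.

Guralnick, Kunyavski\u\i, Plotkin and Shalev \cite[\S5]{GKPS} asked whether the derived length of a finite group is bounded in terms of the derived lengths of its two-generator subgroups. Theorem \ref{th:main} shows that it is, away from finitely many primes that depend on the given bound.

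Our proof passes through varieties of Lie algebras that do not contain $\slt$. Mishchenko \cite{Mi1}, \cite{Mi2} proved the solvability of several classes of such varieties. Theorem \ref{th:lie} below supplies the case we need.

Our arguments give no explicit values of $d(w)$ and $p_0(w)$, and they do not describe what happens at the small primes. The following problem is natural.

\begin{problem}
Does every finite group satisfying $w\equiv1$ have a normal series of $w$-bounded length whose factors are abelian or of $w$-bounded exponent?
\end{problem}

\medskip
\noindent\emph{Notation.} In groups, $[a,b]=aba^{-1}b^{-1}$. The derived series of a group or an algebra is denoted $G^{(k)}$. In both settings $\delta_0(y)=y$, and $\delta_{k+1}$ is the commutator of two copies of $\delta_k$ in disjoint variables. An operator $g$ is \emph{unipotent} if $(g-1)^n=0$ for some $n$. A group \emph{acts nilpotently} on a module if a power of its augmentation ideal annihilates the module.

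\section{General strategy}

We first treat nilpotent groups in characteristic zero.

\begin{theorem}\label{th:nil}
For every non-trivial word $w$ there is $D=D(w)$ such that torsion-free nilpotent groups satisfying $w\equiv1$ have derived length at most $D$.
\end{theorem}

This does not yet settle the case of finite $p$-groups with $p$ large. Their class may exceed $p$, so there is no Lie correspondence. Their graded Lie rings do not help either, because these may have much smaller derived length than the groups. We therefore need a second theorem, which treats $p$-groups and non-nilpotent groups together.

\begin{defn}
A finite series $G=G_0\ge G_1\ge\dots\ge G_r=1$ of normal subgroups is \emph{admissible} if its factors are abelian and, for all $g\in G$ and $n\ge1$, the operator $1+g+\dots+g^{n-1}$ is bijective on each factor.
\end{defn}

Taking $g=1$ shows that the factors are $\Q$-vector spaces. The reason for the definition is the formula
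\begin{equation}\label{eq:root}
(ga)^n=g^n\cdot a^{1+g+\dots+g^{n-1}},
\end{equation}
valid for $a$ in an abelian normal subgroup.

\begin{theorem}\label{th:div}
For every non-trivial word $w$ there is $d=d(w)$ such that groups which have an admissible series and satisfy $w\equiv1$ have derived length at most $d$.
\end{theorem}

\begin{prop}
Theorem $\ref{th:div}$ implies Theorem $\ref{th:main}$.
\end{prop}

\begin{proof}
Take $d$ from Theorem \ref{th:div} and suppose that no $p_0$ works. Groups of odd order are solvable \cite{FT}. Passing to quotients, we get for each $i\ge2$ a finite group $H_i$ which satisfies $w\equiv1$, has order prime to $i!$, and has derived length exactly $d+1$.

For $n\le i$ the $n$th power map is injective on all sections of $H_i$. By \eqref{eq:root}, the operators $1+g+\dots+g^{n-1}$ are then bijective on the factors of the derived series of $H_i$. So in a non-principal ultraproduct of the $H_i$, the ultraproducts of the derived series form an admissible series. This ultraproduct satisfies $w\equiv1$, and $\delta_d$ takes a non-trivial value in it. This contradicts Theorem \ref{th:div}.
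\end{proof}

Theorem \ref{th:nil} is proved in Section \ref{sec:nil} by induction on the length of $w$. Rewriting $w$ in conjugates of its variables, as Magnus did for one-relator groups, gives a Lie identity. This identity prevents an inner derivation from having many independent eigenvalues. We deduce that a counterexample would produce a prime Lie superalgebra with algebraic even elements, and we show that no such algebra exists. Two theorems of Zelmanov are used. Both concern Lie algebras over a field of characteristic zero.

\begin{itemize}
\item[(Z1)] A Lie algebra which satisfies a non-trivial identity, and in which every $\ad z$ is algebraic, is locally finite dimensional \cite{Ze1}.
\item[(Z2)] A Lie algebra satisfying an Engel identity is nilpotent \cite{Ze2} (see also \cite{VL}).
\end{itemize}

Theorem \ref{th:div} is proved in Section \ref{sec:div}. The law gives a linear relation among the translates of a vector by the initial segments of $w$. The characters of a normal subgroup that acts non-nilpotently then satisfy a shorter relation. This allows an induction, in which Theorem \ref{th:nil} controls the unipotent layers. Following the initial segments of a word through a tower of actions is an idea in the spirit of Hall and Higman \cite{HH} and Ab\'ert \cite{Ab}.

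\section{Nilpotent case: details}\label{sec:nil}

\subsection{From a law to a Lie identity}

Let $\V$ be a variety of Lie algebras over $\Q$. In its free algebra on $x,y_1,\dots,y_n$, consider the elements that are multilinear in $y_1,\dots,y_n$ and of arbitrary degree in $x$. They form a module over $\Q[\lambda_1,\dots,\lambda_n]$, where $\lambda_i$ acts by the substitution $y_i\mapsto[x,y_i]$.

For a multilinear monomial $c$ in some of the $y_i$, let $\lambda(c)$ be the sum of the corresponding $\lambda_i$. By the Leibniz rule, for monomials $c_i$ in disjoint variables,
\begin{equation}\label{eq:subst}
f(\lambda)\,g(y_1,\dots,y_n)=0\ \Longrightarrow\ f(\lambda(c_1),\dots,\lambda(c_n))\,g(c_1,\dots,c_n)=0 .
\end{equation}

\begin{theorem}\label{th:lie}
Suppose that $\slt(\Q)\notin\V$ and that
\begin{equation}\label{eq:hyp}
f(\lambda)\,\delta_d(y_1,\dots,y_{2^d})=0
\end{equation}
holds in $\V$ for some $d\ge1$ and some polynomial $f\ne0$. Then $\V$ is solvable.
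\end{theorem}

\begin{proof}[Deduction of Theorem $\ref{th:nil}$]
Let $\V_w$ be defined by the multihomogeneous components of the series $\log w(e^{y_1},\dots,e^{y_r})$. A finitely generated torsion-free nilpotent group is Zariski dense in its Mal'cev completion. So if it satisfies $w\equiv1$, its Lie algebra lies in $\V_w$. It is therefore enough to prove that $\V_w$ is solvable.

The variety $\V_w$ does not contain $\slt$. Otherwise $w$ would be trivial near the identity of $\SL_2(\mathbb C)$, hence on the whole of this group, which contains free subgroups of every finite rank.

We argue by induction on the length of $w$. If some exponent sum of $w$ is non-zero, then $\V_w$ is the zero variety. Otherwise call one of the variables of $w$ $x$, and the others $v_s$. Then $w$ is a non-trivial word $\tilde w$ in the conjugates $v_{s,i}=x^iv_sx^{-i}$, and $\tilde w$ is shorter than $w$. In $\V_w$ we have the identity of formal series
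\[
\log\tilde w\bigl(\exp(e^{it\ad x}Y_s)\bigr)=0 .
\]
Fix indices $s_1,\dots,s_n$, put $Y_s=\sum_{s_j=s}y_j$, and take the part multilinear in $y_1,\dots,y_n$. We obtain
\[
\sum_{\iota}e^{t\langle\iota,\lambda\rangle}h_\iota(y_1,\dots,y_n)=0,
\]
where $\iota$ runs over a finite subset of $\Z^n$. Here $h_\iota$ is the multilinear part of $\log\tilde w$ when $v_{s,i}$ is replaced by the exponential of the sum of those $y_j$ with $(s_j,\iota_j)=(s,i)$.

Comparing coefficients of powers of $t$, we see that $h_\iota$ is annihilated by the non-zero polynomial $\prod_{\iota'\ne\iota}\langle\iota-\iota',\lambda\rangle$. The $h_\iota$, for all choices of $n$ and $s_j$, define $\V_{\tilde w}$. By \eqref{eq:subst}, every multilinear consequence of them is also annihilated in $\V_w$ by a non-zero polynomial. By induction some $\delta_d$ is such a consequence. Now Theorem \ref{th:lie} applies.
\end{proof}

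For the rest of this section $\V$ satisfies the hypotheses of Theorem \ref{th:lie}, and
\[
e=d(d+1)+1,\qquad E=2^e,\qquad k=2e+1 .
\]

\subsection{Independent weights}

Let $\mathfrak f$ be the free Lie algebra on $a_1,b_1,\dots,a_E,b_E$ modulo the monomials with a repeated generator. Give $a_j$ the $j$th basis vector of $\Z^E$ as its weight, and give $b_j$ the opposite weight. Let $I$ be the ideal generated by all $\delta_d(c_1,\dots,c_{2^d})$ in which the $c_i$ are monomials with linearly independent weights.

\begin{lemma}\label{lem:free}
We have $\delta_e([a_1,b_1],\dots,[a_E,b_E])\in I$.
\end{lemma}

\begin{proof}
Call two multihomogeneous elements \emph{linked} if, for some $j$, one involves $a_j$ and the other involves $b_j$. Put $C_0=\mathfrak f$, and let $C_{r+1}$ be spanned by the brackets of linked elements of $C_r$. By the Leibniz rule each $C_r$ is an ideal.

The ideal $C_r$ is spanned by elements $\delta_r(c_1,\dots,c_{2^r})$ whose monomials $c_i$ form a connected graph under linking. In a linear relation among the weights of such $c_i$, linked monomials have equal coefficients, so all the coefficients are equal. Hence every element of $C_d$ of non-zero weight lies in $I$.

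Let $\mathfrak h$ be the subalgebra generated by the $[a_j,b_j]$. Suppose that $\mathfrak h^{(s)}\subset C_r+I$. The space $\mathfrak h^{(s+1)}$ lies in the span of the elements
\[
[X,[a_j,b_j]]=[[X,a_j],b_j]-[[X,b_j],a_j],\qquad X\in\mathfrak h^{(s)}.
\]
So it lies in the span of brackets $[P,g]$, where $g$ is a generator and $P\in C_r+I$ has the weight opposite to that of $g$.

Consider $\delta_d([P_1,g_1],\dots,[P_{2^d},g_{2^d}])$. The Leibniz rule moves $g_1$ from the first argument either to the outside or to another argument. In the latter case two arguments become linked, and the term lies in $C_{r+1}+I$. We treat $g_2,g_3,\dots$ in the same way. Modulo $C_{r+1}+I$, what remains is in the ideal generated by $\delta_d(P_1,\dots,P_{2^d})$. This element is zero or has arguments with independent weights, so it lies in $I$. Thus $\mathfrak h^{(s+d+1)}\subset C_{r+1}+I$.

It follows that $\mathfrak h^{(e-1)}\subset C_d+I$. Then $\mathfrak h^{(e)}$ lies in the span of brackets $[P,g]$ with $P\in C_d+I$ of non-zero weight, and these belong to $I$.
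\end{proof}

\begin{lemma}\label{lem:rank}
Let $c_1,\dots,c_{2^k}$ be multilinear monomials in disjoint sets of variables $y_i$. Select one variable from each of them. Then $W=\delta_k(c_1,\dots,c_{2^k})$ is annihilated in $\V$ by a non-zero polynomial in the $\lambda_i$ of the selected variables alone.
\end{lemma}

\begin{proof}
Suppose not. Then the annihilator of $W$ lies in a prime ideal $\mathfrak p$ which contains no non-zero polynomial in the selected $\lambda_i$. Let $\Omega$ be the residue field of $\mathfrak p$, and let $\mu(c)\in\Omega$ be the image of $\lambda(c)$. The values of $\mu$ on the selected variables are algebraically independent.

We need the following remark. Let $\Lambda\subset\Omega$ be an additive subgroup. Let $c$ be a monomial with $\mu(c)\in\Lambda$ which involves a variable $y$ with $\mu(y)\notin\Lambda$. Then $c$ is a linear combination of monomials $[a,b]$ in the same variables with $\mu(a),\mu(b)\notin\Lambda$. To see this, write $c=\pm[c',c'']$ with $y$ in $c'$. If $\mu(c')\notin\Lambda$, we are done. Otherwise $\mu(c'')\in\Lambda$, and we apply induction to $c'$ and the Leibniz rule to $c''$.

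Write $W=\delta_e(W_1,\dots,W_E)$. Each $W_j$ involves $2E$ selected variables. Let $\Lambda_0$ be the field generated by $\mu(W_1),\dots,\mu(W_E)$. Apply the remark to $W_1,W_2,\dots$ in turn, writing $W_j$ in terms of monomials $[a_j,b_j]$. At the $j$th step take for $\Lambda$ the algebraic closure in $\Omega$ of $\Lambda_0(\mu(a_1),\dots,\mu(a_{j-1}))$. Its transcendence degree is less than $2E$, so the remark applies.

In this way $W$ becomes a linear combination of elements
\[
\delta_e([a_1,b_1],\dots,[a_E,b_E])
\]
in which the $\mu(a_j)$ are algebraically independent over $\Lambda_0$ and $\mu(a_j)+\mu(b_j)\in\Lambda_0$. By Lemma \ref{lem:free}, $W$ is then a linear combination of monomials each of which contains a submonomial $\delta_d(c'_1,\dots,c'_{2^d})$ with algebraically independent $\mu(c'_i)$. By \eqref{eq:subst} and \eqref{eq:hyp}, each such monomial is annihilated by a polynomial outside $\mathfrak p$. The product of these polynomials annihilates $W$ and is not in $\mathfrak p$, a contradiction.
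\end{proof}

\subsection{Shortening of operators}

We say that a Lie superalgebra $L=L_0\oplus L_1$ lies in $\V$ if it satisfies the multilinear identities of $\V$, read with the usual sign rule. Ideals are always graded, and $\Id(a)$ is the ideal generated by $a$. An \emph{operator of length} $\ell\ge0$ is a product of $\ell$ maps $\ad b$ with $b\in L$ homogeneous.

The next lemma plays the role of the sparse identities of Razmyslov \cite{Ra}.

\begin{lemma}\label{lem:short}
For every $c\ge1$ there is $B$ with the following property. Let $L$ be a superalgebra in $\V$, let $\eps\in\{0,1\}$, and let $\tau\in L_\eps^{\otimes2^c}$. Let $J$ be the span of the elements
\[
\delta_c\bigl((u_1\otimes\dots\otimes u_{2^c})\tau\bigr),
\]
where the $u_i$ are operators. Let $J_B$ be the ideal generated by those of them in which all $u_i$ have length less than $B$. Then $J$ is an ideal, and $J^{(k)}\subset J_B$.
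\end{lemma}

\begin{proof}
The Leibniz rule shows that $J$ is an ideal. Put $n=2^{k+c}$ and $M=2^k$. Divide the arguments of $\delta_{k+c}=\delta_k(\delta_c,\dots,\delta_c)$ into $M$ blocks of size $2^c$.

Let $\mathfrak l$ be a free Lie algebra on countably many further variables, and let $U$ be its enveloping algebra. Let $R\subset U^{\otimes n}$ be the kernel of the map
\[
u_1\otimes\dots\otimes u_n\longmapsto\delta_{k+c}(u_1y_1,\dots,u_ny_n)
\]
into the free algebra of $\V$. Since the $y_s$ are free generators, $R$ is a right ideal. Filter $U^{\otimes n}$ by the $n$-tuples of Poincar\'e--Birkhoff--Witt degrees, ordered lexicographically. Then $\gr R$ is an ideal of the commutative algebra $S(\mathfrak l)^{\otimes n}$. For $z\in\mathfrak l$, write $z^{(s)}$ for $z$ placed in the $s$th factor.

Select one position $s_j$ in each block. Lemma \ref{lem:rank} gives a polynomial $h\ne0$ such that $h(z^{(s_1)},\dots,z^{(s_M)})\in R$ for all $z\in\mathfrak l$. Taking its leading monomial, we find $N\ge1$ such that
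\[
\prod_j(z^{(s_j)})^N\in\gr R\quad\text{for all }z\in\mathfrak l .
\]
Put $z=\sum_{i=1}^Mt_iz_i$ and $X_{ij}=z_i^{(s_j)}$. Then $\gr R$ contains all coefficients of $\prod_j(\sum_it_iX_{ij})^N$, regarded as a polynomial in the $t_i$. For numerical values of the $X_{ij}$, these coefficients vanish simultaneously only if a column of $(X_{ij})$ is zero. By the Nullstellensatz, $\gr R$ contains $\prod_jX_{jj}^B$ for some $B$ independent of the $z_i$. We take one $B$ for all selections.

Since $S^B(\mathfrak l)$ is spanned by $B$th powers, $\gr R$ contains every homogeneous component in which each block has a position of degree at least $B$. The lexicographic order is a well-ordering. Hence, modulo $R$, the space $U^{\otimes n}$ is spanned by products in which some block consists of operators of length less than $B$.

The ideal $R$ is multihomogeneous in the generators of $\mathfrak l$. So multilinear products are rewritten by multilinear identities of $\V$. These hold in $L$, with signs that depend only on parities. Evaluating them with $\tau$ in every block gives $J^{(k)}\subset J_B$.
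\end{proof}

\subsection{A prime superalgebra}

Let $\cF$ be the free superalgebra of $\V$ on countably many even and countably many odd generators. The use of Young diagrams in the next lemma is taken from Zelmanov's proof of (Z2).

\begin{lemma}\label{lem:super}
Let $g(z_1,\dots,z_r)$ be a multilinear monomial with homogeneous coefficients from $\cF$. Suppose that $g(z_1,\dots,z_r)$ generates a solvable ideal whenever the $z_i$ are distinct free generators, of any parities, not occurring in the coefficients. Then all values of $g$ together generate a solvable ideal of $\cF$.
\end{lemma}

\begin{proof}
Let $c$ bound the derived lengths in the hypothesis. Choose $K$ with $2^{K/2^r}>\sum_{j<c}\binom Kj$, and put $N=2^K$. It is enough to show that
\[
\Phi=\delta_K\bigl(u_1g(y_{11},\dots,y_{1r}),\dots,u_Ng(y_{N1},\dots,y_{Nr})\bigr)=0,
\]
where the $u_j$ are operators and the $y_{ji}$ are new even generators. Indeed, one passes to arbitrary homogeneous values of the $y_{ji}$ by tensoring $\cF$ with a Grassmann algebra.

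For $S\subset\{1,\dots,N\}$, let $e^+_{S,i}$ and $e^-_{S,i}$ be the symmetrizer and the antisymmetrizer in the variables $y_{ji}$, $j\in S$. A Young diagram with $|S|$ boxes has a row or a column of length at least $\sqrt{|S|}$. Hence the identity of the group algebra of $\mathrm{Sym}(S)$ is a sum of left multiples of elements $e^\pm_{S',i}$ with $S'\subset S$ and $|S'|\ge\sqrt{|S|}$. We apply this for $i=1,\dots,r$ in turn. It remains to prove that $\prod_ie^{\pm}_{S,i}\,\Phi=0$ for all choices of signs and all $S$ with $|S|\ge N^{1/2^r}$.

For each $i$, replace all $y_{ji}$ with $j\in S$ by one new generator $z_i$. Take it even if the $i$th sign is $+$, and odd otherwise. Call the result $\Psi$. By induction on $K$, a value of $\delta_K$ with more than $\sum_{j<c}\binom Kj$ arguments in an ideal lies in the $c$th derived term of that ideal. Therefore $\Psi=0$.

Now substitute $z_i\mapsto\sum_{j\in S}\eta_{ji}\otimes y_{ji}$, where the $\eta_{ji}$ are Grassmann monomials in disjoint variables and of the same parity as $z_i$. The coefficient of $\prod\eta_{ji}$ in the image of $\Psi$ is $\pm\prod_ie^{\pm}_{S,i}\,\Phi$.
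\end{proof}

A non-zero superalgebra is \emph{prime} if the bracket of any two non-zero ideals is non-zero. The second half of the next proof is a graded form of the central closure of \cite{EMO}.

\begin{lemma}\label{lem:prime}
If $\V$ is not solvable, then it contains a prime superalgebra $Q$ over a field $C\supset\Q$ with the following property.
\begin{itemize}
\item[$(*)$] If $q_0,\dots,q_n\in Q$ have the same parity and are linearly independent over $C$, then some homogeneous linear combination $u$ of operators satisfies $uq_0\ne0$ and $uq_1=\dots=uq_n=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:super} with $g=z_1$, some generator $a_0$ of $\cF$ generates a non-solvable ideal. Suppose that $a_i$ is homogeneous and $\Id(a_i)$ is not solvable. Apply Lemma \ref{lem:short} with $c=1$ and $\tau=a_i\otimes a_i$. It shows that the elements $[ua_i,u'a_i]$, with $u$ and $u'$ of length less than $B$, generate a non-solvable ideal. They are the values of finitely many multilinear monomials. By Lemma \ref{lem:super}, one such value $a_{i+1}\in[\Id(a_i),\Id(a_i)]$ generates a non-solvable ideal.

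Let $P$ be the quotient of $\cF$ by an ideal which is maximal among those containing no $a_i$. Each non-zero ideal of $P$ contains almost all $a_i$, so $P$ is prime.

Let $A$ be the unital algebra generated by $\ad P$ and the parity automorphism. The $A$-submodules of $P$ are its ideals, and any two non-zero ones intersect. So the injective hull $\widehat P$ of the $A$-module $P$ is indecomposable, and $H=\End_A\widehat P$ is a local ring. Its maximal ideal $\mathfrak r$ consists of the non-injective maps.

Let $\varphi\in\mathfrak r$, and put $I=P\cap\varphi^{-1}P$ and $I'=P\cap\ker\varphi\ne0$. Then
\[
[I',\varphi I]=\varphi[I',I]=[I,\varphi I']=0 .
\]
Hence $\varphi I=0$. Since $\varphi I=P\cap\varphi P$, we get $\varphi P=0$. Thus the division ring $C=H/\mathfrak r$ acts on $Q=HP$.

Given $\varphi,\psi\in H$, choose a non-zero ideal $I$ with $\varphi I,\psi I\subset P$. For $a,b\in I$ we have $\varphi\psi[a,b]=[\varphi a,\psi b]=\psi\varphi[a,b]$. So $\varphi\psi-\psi\varphi\in\mathfrak r$, and $C$ is a field. The maps $\ad b$, $b\in P$, are $C$-linear on $Q=CP$. Therefore the bracket extends $C$-bilinearly to $Q$. The resulting superalgebra lies in $\V$, and it is prime because its non-zero ideals meet $P$.

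Finally, suppose that every $u\in A$ which kills $q_1,\dots,q_n$ also kills $q_0$. Then the map $(uq_1,\dots,uq_n)\mapsto uq_0$ extends to a homomorphism $\widehat P^{\,n}\to\widehat P$. This gives $q_0\in\sum_{i\ge1}Cq_i$, which is false. So a suitable $u\in A$ exists. On elements of a fixed parity it acts as a linear combination of operators, and one of the two homogeneous components of this combination satisfies $(*)$.
\end{proof}

\begin{lemma}\label{lem:alg}
There is $n$ such that, for every $z\in Q_0$, the map $\ad z$ is algebraic over $C$ of degree less than $n$ on each of $Q_0$ and $Q_1$.
\end{lemma}

\begin{proof}
Put $m=2^k$, and take $B$ from Lemma \ref{lem:short} with $c=k$. Consider the monomials $\delta_k(u_1y_1,\dots,u_my_m)$, where the $u_s$ are operators of length less than $B$ in distinct new variables. Up to renaming there are finitely many of them. By Lemma \ref{lem:rank}, one non-zero polynomial $h=\sum h_\alpha\lambda_1^{\alpha_1}\cdots\lambda_m^{\alpha_m}$ annihilates them all. Take $n>\deg h$.

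Write $Z=\ad z$. For homogeneous $a\in Q$ put
\[
\tau=\sum_\alpha h_\alpha\,Z^{\alpha_1}a\otimes\dots\otimes Z^{\alpha_m}a .
\]
For this $\tau$ we have $J_B=0$. By Lemma \ref{lem:short} the ideal $J$ is solvable, so $J=0$.

Suppose that $a,Za,\dots,Z^{n-1}a$ are linearly independent over $C$. Fix $\alpha$ with $h_\alpha\ne0$. By $(*)$, for each $s$ there is $u_s$ which kills $Z^ja$ for all $j<n$, $j\ne\alpha_s$, while $b_s=u_sZ^{\alpha_s}a\ne0$. Then $J=0$ gives $\delta_k(\Id(b_1),\dots,\Id(b_m))=0$. This is impossible in a prime superalgebra.

So every homogeneous element is killed by a non-zero polynomial in $Z$ of degree less than $n$. In a torsion $C[Z]$-module, the least common multiple of the orders of two elements is again the order of an element. Hence one such polynomial kills all of $Q_0$, and one kills all of $Q_1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:lie}}

Suppose that $\V$ is not solvable, and take $Q$ and $n$ as above. Let $\cN$ be the set of $z\in Q_0$ such that $\ad z$ is nilpotent on $Q$. For these $z$ we have $(\ad z)^n=0$.

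By (Z1), two elements of $Q_0$ generate a finite dimensional subalgebra over $C$. It is solvable, since otherwise it would contain $\slt$ after extension of scalars. Its elements act algebraically on $Q$. By the Poincar\'e--Birkhoff--Witt theorem they generate a finite dimensional algebra of operators, which is triangular over $\overline C$ by Lie's theorem. Hence $\cN$ is a subspace containing $[Q_0,Q_0]$.

Regard $Q$ as an abelian Lie algebra on which $\cN$ acts. The semidirect product is $2n$-Engel, hence nilpotent by (Z2). Thus $(\ad\cN)^tQ=0$ for some $t$. Put $M_j=(\ad\cN)^jQ_1$. Choose a non-zero ideal $J$ with $J_1\subset M_j$ and with $j\le t$ as large as possible.

We claim that $h=[a,a]\in\cN$ for all $a\in J_1$. Suppose not. Then $J_1\ne0$, so $j<t$. In the Fitting decomposition $Q=Q^0\oplus Q^*$ of $\ad h$, the part $Q^*$ on which $\ad h$ is invertible is non-zero. Since $[Q^0,Q^*]\subset Q^*$, the space $I=Q^*+[Q^*,Q^*]$ is an ideal. We have $Q^*_0=[h,Q^*_0]\subset\cN$. Since $\ad h=2(\ad a)^2$, we also have
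\[
Q^*_1=[a,Q^*_0]\subset M_{j+1}.
\]
So $I_1=Q_1^*+[Q^*_0,Q^*_1]\subset M_{j+1}$, contrary to the choice of $j$. This proves the claim.

It follows that the even part of $H=[J,J]$ lies in $\cN$. By induction the odd part of $H^{(i)}$ lies in $M_i$. Thus $H^{(t)}$ lies in the nilpotent algebra $\cN$, and $J$ is solvable. This contradicts the primeness of $Q$. \qed

\section{Divisible case: details}\label{sec:div}

Every non-trivial law implies a non-trivial law in two variables. So we may assume that $w=w(x,y)$ is a reduced word of length $m$. Let $w_0=1,w_1,\dots,w_m=w$ be its initial segments, and let $D$ be as in Theorem \ref{th:nil}.

\subsection{Divisibility}

\begin{lemma}\label{lem:div}
If $G$ has an admissible series, then $G$ is uniquely divisible, and $G'$ has an admissible series.
\end{lemma}

\begin{proof}
By \eqref{eq:root} and induction, all the groups $G/G_i$ are uniquely divisible. Let $H\le G$ be closed under taking roots. Then the series $H\cap G_i$ is admissible. Indeed, the operators $1+g+\dots+g^{n-1}$ are injective on its factors. They are surjective because, for $g\in H$ and $a\in H\cap G_i$, the $n$th root of $g^na$ lies in $H\cap gG_i$.

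It remains to show that $G/G'$ is torsion-free. We use induction on the length $r$ of the series, the case $r\le1$ being clear. The subgroup $[G_{r-1},G]$ is a $\Q$-subspace of $G_{r-1}$. Factoring it out preserves admissibility and does not change $G/G'$. So we may assume that $G_{r-1}$ is central. Then $G_{r-2}$ is divisible of class at most two, and its derived subgroup is a $\Q$-subspace of $G_{r-1}$. We factor this out too. Now $G_{r-2}$ is abelian, and omitting $G_{r-1}$ gives a shorter admissible series.
\end{proof}

Let $\cD$ be the class of groups which satisfy $w\equiv1$ and are homomorphic images of groups with an admissible series. It is closed under taking quotients, derived subgroups and ultrapowers. In a group from $\cD$, every term of the derived series is divisible.

\subsection{Dependent vectors}

Modules are right modules.

\begin{defn}
Let $0\le k\le m$. An element $\psi$ of a $\Gamma$-module is \emph{$k$-dependent} if for all $x,y\in\Gamma$ there are $\eps_0,\dots,\eps_k\in\{0,\pm1\}$, not all zero, such that
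\[
\sum_{j=0}^k\eps_j\,\psi\,w_j(x,y)=0 .
\]
\end{defn}

The coefficients may depend on $x$ and $y$. Translates of $k$-dependent vectors are $k$-dependent, and so are their images under module homomorphisms. The only $0$-dependent vector is zero.

Let $B$ be a normal subgroup of $\Gamma$ and let $A$ be an abelian group. Then $\Hom(B,A)$ is a $\Gamma$-module under $(\chi g)(b)=\chi(gbg^{-1})$. For fixed $x,y\in\Gamma$ define maps $c_j\colon B\times B\to B$ by
\[
w_j(bx,b'y)=c_j(b,b')\,w_j(x,y).
\]
For $\chi\in\Hom(B,A)$, each $\chi\circ c_j$ is a homomorphism.

\begin{lemma}\label{lem:fox}
If $\chi\circ c_i=\chi\circ c_j$ for some $i<j$, then $\sum_{l<j}\eps_l\,\chi\,w_l(x,y)=0$ with $\eps_l\in\{0,\pm1\}$ not all zero.
\end{lemma}

\begin{proof}
By symmetry we may assume that the $j$th letter of $w$ is $x^{\pm1}$. Putting $b'=1$ gives
\[
{\sum}'\chi w_{l-1}-{\sum}''\chi w_l=0 .
\]
Here $l$ runs over the positions in $(i,j]$ occupied by $x$ in the first sum, and by $x^{-1}$ in the second. The indices that occur are distinct, because $w$ is reduced. If the $j$th letter is $x$, they are all less than $j$. If it is $x^{-1}$, multiply the relation by $x$. It becomes $\sum'\chi w_l-\sum''\chi w_{l-1}=0$, and now the indices are distinct and less than $j$.
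\end{proof}

\subsection{Passing to a shorter relation}

We use two combinatorial facts. A group is not a union of finitely many cosets of subgroups of infinite index (B.~H.~Neumann \cite{Ne}). Given $r$, $R$ and a number of colours, there is $q_0$ such that every colouring of $\Z^r$ has a monochromatic set $v+q\{0,\dots,R-1\}^r$ with $1\le q\le q_0$ (Gallai, see \cite{GRS}).

\begin{lemma}\label{lem:sep}
Let $\psi\ne0$ be a $k$-dependent vector in a $\Q\Gamma$-module $V$, let $B$ be normal in $\Gamma$, and let $\Omega$ be a field. In each of the following cases $\chi\in\Hom(B,\Omega^\times)$ is $(k-1)$-dependent.
\begin{itemize}
\item[(a)] The group $B$ acts on $V$ as a divisible abelian group, and $\chi$ comes from a ring homomorphism $\Q B\to\Omega$ that vanishes on the annihilator of $\psi$.
\item[(b)] The group $B$ is divisible, $V$ is an $\Omega\Gamma$-module, $B'$ acts by scalars through a character $\theta$, and $\chi(b)=\theta([a,b])$ for a fixed $a\in B$.
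\end{itemize}
\end{lemma}

\begin{proof}
Note that $k\ge1$. Fix $x,y$ and put $\chi_j=\chi\circ c_j$. By Lemma \ref{lem:fox} it is enough to derive a contradiction from the assumption that $\chi_0,\dots,\chi_k$ are distinct. Put $T=k+1$. Take $q_0$ from Gallai's theorem for $r=k+2$, $R=T^k$ and $3^{k+1}$ colours.

For $i\ne j$ the image of $\chi_j/\chi_i$ is a non-trivial divisible group. So all non-zero powers of $\chi_j/\chi_i$ have kernels of infinite index. By Neumann's lemma we can choose $\beta_0,\dots,\beta_k\in B\times B$ one after another so that the numbers $\nu_{ji}=\chi_j(\beta_i)/\chi_i(\beta_i)$ satisfy, for every $j$,
\begin{equation}\label{eq:gen}
\prod_{i\ne j}\nu_{ji}^{\,r_i}\ne1\quad\text{whenever }0<\max_{i\ne j}|r_i|\le q_0^2T .
\end{equation}

For $t\in\Z^{k+1}$ put
\[
\beta(t)=\prod_i\beta_i^{t_i},\qquad n(t)=\prod_ic_i(\beta_i)^{-t_i},\qquad
g_j(t)=\prod_{i\ne j}\bigl(c_j(\beta_i)c_i(\beta_i)^{-1}\bigr)^{t_i}.
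\]
Then $n(t)c_j(\beta(t))\equiv g_j(t)$ modulo $B'$. The element $g_j(t)$ does not depend on $t_j$, and $\chi(g_j(t))=\prod_{i\ne j}\nu_{ji}^{t_i}$.

In case (a) put $a=1$. For $s\in\Z$ the vector $\psi a^sn(t)$ is $k$-dependent. We apply this to the pair $(bx,b'y)$, where $(b,b')=\beta(t)$, and get a relation
\begin{equation}\label{eq:rel}
\sum_{i=0}^k\eps_i\,\gamma_i(t)\,\psi a^sg_i(t)\,w_i(x,y)=0 .
\end{equation}
The $\gamma_i(t)$ are non-zero scalars independent of $s$, and they equal $1$ in case (a). Colour $(t,s)$ by one such choice of $(\eps_i)$. Then \eqref{eq:rel} holds with constant $\eps_i$ on a cube with side $T^k$ and step $q\le q_0$. Fix $j$ with $\eps_j\ne0$.

In case (a), take differences with step $q$ in all the directions $t_i$, $i\ne j$. This kills every term except the $j$th, and leaves
\[
\psi\,g_j(t)\prod_{i\ne j}\Bigl(\bigl(c_j(\beta_i)c_i(\beta_i)^{-1}\bigr)^q-1\Bigr)=0 .
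\]
Applying $\chi$ gives $\prod_{i\ne j}(\nu_{ji}^q-1)=0$, contrary to \eqref{eq:gen}.

In case (b), fix $t_j$ and let each other $t_i$ run through $T$ consecutive values in the cube. For each $s$ this gives $T^k$ relations. For $i\ne j$ the element $g_i(t)$ is the same along each line in the direction $t_i$. So the terms with $i\ne j$ are eliminated by imposing $kT^{k-1}<T^k$ linear conditions on the coefficients of a combination of these relations. Hence there are scalars $\kappa(t)$, independent of $s$ and not all zero, with $\sum_t\kappa(t)\,\psi a^sg_j(t)=0$. Multiplying by $a^{-s}$, we get
\[
\sum_t\kappa(t)\,\chi(g_j(t))^s\,\psi g_j(t)=0 .
\]
This holds for $T^k$ values of $s$ forming a progression with difference $q$. By \eqref{eq:gen}, the $T^k$ numbers $\chi(g_j(t))^q$ are distinct. The Vandermonde determinant now gives $\kappa(t)\psi g_j(t)=0$ for all $t$, so $\psi=0$. This is a contradiction.
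\end{proof}

\subsection{Removing unipotent subgroups}

Fix $k$. Call an element $z$ \emph{visible} in a group $\Gamma$ if it is not unipotent on some $\Q\Gamma$-module spanned by $k$-dependent vectors. Passing to an ultrapower, we may then assume that the module is generated by a single $k$-dependent vector.

\begin{lemma}\label{lem:remove}
Let $V$ be a $\Q M$-module spanned by $k$-dependent vectors, and let $z\in M$ be non-unipotent on $V$. Let $K$ be normal in $M$. Suppose that for all finite sets $X\subset M$ and $Y\subset K$ there is a subgroup $K_0\le M$ which contains $Y$, is normalized by $X$, and acts nilpotently on $V$. Then the image of $z$ is visible in $M/K$.
\end{lemma}

\begin{proof}
Take $X$ containing $z$, take $Y$ and $K_0$ as in the statement, and put $H=\langle X,K_0\rangle$. Let $\psi\in V$ be $k$-dependent and let $g_1,\dots,g_r\in K_0$. The map
\[
(t_1,\dots,t_r)\longmapsto\psi g_1^{t_1}\cdots g_r^{t_r}
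\]
is polynomial on $\Z^r$, and its values are $k$-dependent. Now $\Z^r$ is not covered by the zero sets of finitely many non-zero polynomial maps. So for fixed $x,y$ a single relation holds for all these values. In particular, $\psi(g_1-1)\cdots(g_r-1)$ is $k$-dependent.

Let $I$ be the augmentation ideal of $K_0$. We have shown that the $H$-modules $VI^r/VI^{r+1}$ are spanned by vectors that are $k$-dependent for $H$. Only finitely many of these modules are non-zero, so $z$ is not unipotent on one of them. Hence for every $n$ some $H$-module contains a $k$-dependent vector which is fixed by $Y$ and is not killed by $(z-1)^n$.

Take the ultraproduct of these modules over the triples $(X,Y,n)$, using an ultrafilter that contains all final segments. It is an $M$-module. It contains a $k$-dependent vector which is fixed by $K$ and is killed by no power of $z-1$. This vector generates the required module for $M/K$.
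\end{proof}

We also recall a standard fact.

\begin{lemma}\label{lem:unip}
A solvable group $U$ of unipotent operators on a $\Q$-vector space $V$ is torsion-free and locally nilpotent.
\end{lemma}

\begin{proof}
It is enough to show that finitely generated subgroups of $U$ act nilpotently. By induction on the derived length this holds for $U'$. Suppose that it holds for a subgroup $H\supset U'$, and let $g\in U$. The span of $H-1$ is a locally nilpotent algebra, and conjugation by $g$ is a unipotent automorphism of it. So any finite subset of $H-1$ lies in a nilpotent subalgebra $\mathfrak a$ normalized by $g$. Since $g$ is unipotent on the factors $V\mathfrak a^i/V\mathfrak a^{i+1}$, the property holds for $\langle H,g\rangle$. We finish by adjoining finitely many elements in this way.
\end{proof}

\subsection{The induction}

\begin{prop}\label{prop:ind}
For every $k\le m$ there is $d_k$ such that, for all $\Gamma\in\cD$, the group $\Gamma^{(d_k)}$ fixes every $k$-dependent vector in every $\Q\Gamma$-module.
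\end{prop}

\begin{proof}
Take $d_0=0$. Let $k\ge1$ and $d=d_{k-1}$. The characters of a divisible group form a torsion-free group, which embeds in a $\Q$-vector space. So by induction, for $\Gamma\in\cD$, every character $\chi$ arising in Lemma \ref{lem:sep} is fixed by $\Gamma^{(d)}$. We prove the following claim in two steps.

\smallskip
\emph{Claim. Let $\Gamma\in\cD$ and $\Gamma^{(L)}=1$, where $L\ge2d+3$. If $z\in\Gamma^{(d)}$ is visible in $\Gamma$, then it is visible in $\Gamma^{(d)}/\Gamma^{(L-1)}$.}

\smallskip
\emph{Step} 1. Put $M=\Gamma^{(d)}$ and $B=\Gamma^{(L-1)}$. Let $V$ be a module showing that $z$ is visible, and let $h\in M$. We assert that there is $n$ with $([b,h]-1)^n=0$ on $V$ for all $b\in B$.

If not, pass to ultrapowers $\Gamma^*$, $B^*$, $V^*$. There we find $b\in B^*$ and a $k$-dependent $\psi\in V^*$ which is killed by no power of $[b,h]-1$. Some prime ideal of $\Q B^*$ contains the annihilator of $\psi$ but not $[b,h]-1$. It gives a character $\chi$ as in Lemma \ref{lem:sep}(a) with $\chi([b,h])\ne1$. But $h\in(\Gamma^*)^{(d)}$ fixes $\chi$. This proves the assertion.

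The logarithms of the elements of $[B,h]$ form an additive group of commuting operators whose $n$th powers vanish. By polarization, any product of $n$ of them vanishes. Thus $[B,h]$ acts nilpotently on $V$. For a finitely generated subgroup $H=\langle h_1,\dots,h_r\rangle\le M$, the group $[B,H]=\prod_i[B,h_i]$ is normalized by $H$ and also acts nilpotently. By Lemma \ref{lem:remove}, $z$ is visible in $\Gamma_1=M/[B,M]$.

\smallskip
\emph{Step} 2. The image $Z$ of $B$ in $\Gamma_1$ is central. Put $M_1=\Gamma_1^{(d)}$ and $N=\Gamma_1^{(L-d-2)}$. Then $N'=Z$ and $N\le M_1'$. Let $V=\psi\,\Q\Gamma_1$, with $\psi$ a $k$-dependent vector, be a module on which $z$ is not unipotent. We show that every $c\in Z$ is unipotent on $V$.

Suppose that $c$ is not. Localize $V$ at the central element $c-1$. The result is a non-zero cyclic module over the localized group algebra, so it has a simple quotient $W$. The image of $\psi$ in $W$ is non-zero and $k$-dependent, and we again call it $\psi$. Let $\Omega$ be the centre of the endomorphism ring of $W$. It is a field, and $Z$ acts on $W$ through a character $\theta\colon Z\to\Omega^\times$ with $\theta(c)\ne1$.

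By Lemma \ref{lem:sep}(b), the characters $\theta([a,\cdot\,])$ of $N$, for $a\in N$, are fixed by $M_1$. So they are trivial on $[N,M_1]$. Consequently the normal subgroup $R=[N,M_1]Z$ acts on $W$ as an abelian group. This abelian group is divisible, since $Z$ and $R/Z=[N/Z,M_1]$ are divisible.

Choose a prime ideal of $\Q R$ containing the annihilator of $\psi$ but not $c-1$. By Lemma \ref{lem:sep}(a), the corresponding character $\chi$ of $R$ is fixed by $M_1$. The three subgroups lemma gives
\[
c\in[N,N]\le[N,M_1']\le[[N,M_1],M_1]\le\ker\chi .
\]
This contradicts $\chi(c)\ne1$.

So finitely generated subgroups of the central subgroup $Z$ act nilpotently on $V$. By Lemma \ref{lem:remove}, $z$ is visible in $\Gamma_1/Z=M/B$. The Claim is proved.

\smallskip
Now put $d_k=(D+1)(d+1)+2d+3$. Let $\Gamma\in\cD$ act on a module $V$ generated by a $k$-dependent vector. We may assume that the action is faithful. Suppose that the derived length $L$ of $\Gamma$ exceeds $d_k$, and put $U=\Gamma^{(L-D-1)}$.

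If some $z\in U$ were visible in $\Gamma$, then $D+1$ applications of the Claim would make it visible in $\Gamma^{((D+1)d)}/U$. But its image there is trivial. Hence all elements of $U$ are unipotent on $V$. By Lemma \ref{lem:unip} and Theorem \ref{th:nil} we get $U^{(D)}=1$. This says that $\Gamma^{(L-1)}=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th:div}$]
Let $G$ satisfy $w\equiv1$ and have an admissible series $(G_i)$. For $B=G_i$ the law gives $c_m=c_0=1$. By Lemma \ref{lem:fox}, every element of $\Hom(G_i/G_{i+1},\Q)$ is $(m-1)$-dependent. By Proposition \ref{prop:ind}, the group $M=G^{(d_{m-1})}$ fixes all these functionals. So it centralizes all the factors $G_i/G_{i+1}$, and is therefore nilpotent. It is also torsion-free. Theorem \ref{th:nil} gives $M^{(D)}=1$, and we may take $d(w)=d_{m-1}+D$.
\end{proof}

\section{Appendix}

\subsection{Small primes cannot be allowed}

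\begin{prop}
For every prime $p$ there is a finitely generated non-solvable group which is residually a finite $p$-group and satisfies one of the laws $u_n\equiv1$ of \eqref{eq:u}.
\end{prop}

\begin{proof}
Let $R=\F_p[t_i:i\in\Z]/(t_i^p)$, and let $\mathfrak m$ be the ideal generated by the $t_i$. Every $r\in\mathfrak m$ satisfies $r^p=0$. Let $N$ be the kernel of $\SL_3(R)\to\SL_3(R/\mathfrak m)$, and let $G=N\rtimes\langle s\rangle$, where $s$ shifts the variables. Reducing the indices and the exponent of $s$ modulo powers of $p$ shows that $G$ is residually a finite $p$-group.

Let $x=as^i$ and $y=bs^j$ with $a,b\in N$. Then $u_2\in N$, and $u_n$ is a value of $\delta_{n-2}$ on conjugates of $u_2$ by words of length $n-2$ in $x,y$. These conjugates are products of shifts of $a^{\pm1}$ and $b^{\pm1}$ by amounts $\alpha i+\beta j$ with $|\alpha|,|\beta|=O(n)$. So they lie in $1+M_3(\mathfrak n)$, where $\mathfrak n$ is a non-unital subring of $\mathfrak m$ with $O(n^2)$ generators. Such a ring is nilpotent of index $O(pn^2)$, with an absolute implied constant. On the other hand $u_n\in1+M_3(\mathfrak n^{2^{n-2}})$. Hence $u_n\equiv1$ holds in $G$ for all large $n$.

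Take the subgroup generated by $s$ and the six elementary matrices $e_{\alpha\beta}(t_0)$. By the commutator formula for elementary matrices, its $k$th derived subgroup contains $e_{12}(t_1t_2\cdots t_{2^k})\ne1$. So this subgroup is not solvable.
\end{proof}

\end{document}
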